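\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
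\DeclareMathOperator{\End}{End}

\begin{document}

\title[Singularities of Higgs moduli for real groups]{Normality and rational
singularities for the moduli of Higgs bundles of a real group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a connected real semisimple Lie group with finite center, and let
$X$ be a compact Riemann surface of genus $g\geq 2$. We prove that every
connected component of the moduli space of $G$--Higgs bundles on $X$ is an
irreducible normal variety with rational singularities. One case has to be
excluded: $g=2$, with a factor $\mathfrak{sl}(2,\RR)$ of Euler number zero.
Consequently, in each remaining component of the character variety the Zariski
dense representations form a connected set, and every local minimum of the
Hitchin function is global. The theorem also holds for cyclic Higgs bundles
and for systems of Hodge bundles. It extends results that were known for
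complex groups.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space of Higgs bundles on a compact Riemann surface of genus
$g\geq 2$ is usually singular. For a complex structure group its singularities
are well understood. Simpson proved that the moduli space of Higgs vector
bundles of degree zero is normal and irreducible \cite[Theorem 11.1]{Si2}, and
Li found the irreducible components of the representation variety for every
complex semisimple group \cite{Li}. Bellamy and Schedler showed that in type A
the singularities of the character variety are symplectic, hence rational
\cite{BS}. The representation variety itself has rational singularities. This
was proved by Aizenbud and Avni in large genus \cite{AA}, by Budur in type A
\cite{Bu}, and by Herbig, Schwarz and Seaton for all complex semisimple groups
and all $g\geq 2$ \cite{HSS}.

For a real group $G$ the character variety is only a real semialgebraic set,
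but the moduli space $\cM(G)$ of $G$--Higgs bundles makes it into a complex
algebraic scheme. Since the work of Goldman \cite{Go} and Hitchin
\cite{Hi1,Hi2}, its connected components have been studied by minimizing the
$L^2$ norm of the Higgs field; see \cite{BGG,BGGH,GGM2,ABC,BCGGO}. That method
cannot tell whether a connected component consists of several irreducible
components meeting along the singular locus. For example, for ${\rm U}(p,q)$ it
proves in \cite{BGG} the connectedness of the closure of the stable locus. The
difficulty does occur: March\'e and Wolff found that in genus two the
non--elementary representations in ${\rm PSL}(2,\RR)$ of Euler number zero form
a disconnected set \cite{MW}.

At a representation with compact centralizer the deformations are
unobstructed, and $\cM(G)$ is locally a quotient of a vector space. This covers
the Cayley components of \cite{BCGGO}. Elsewhere $\cM(G)$ is locally a quotient
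of an intersection of quadrics. To our knowledge, the normality of $\cM(G)$ and
the irreducibility of its components have remained open, even for the families
${\rm SL}(n,\RR)$, ${\rm Sp}(2n,\RR)$ and ${\rm SU}(p,q)$. We settle both
questions.

Let $X$ be a compact connected Riemann surface of genus $g\geq 2$, and let $G$
be a connected real semisimple Lie group with finite center. An ideal of
${\rm Lie}(G)$ isomorphic to $\mathfrak{sl}(2,\RR)$ gives a homomorphism
$G\longrightarrow{\rm PSL}(2,\RR)$. It therefore assigns an Euler number to
each connected component of $\cM(G)$.

\begin{theorem}\label{main}
Let $M$ be a connected component of $\cM(G)$. If $g=2$, assume that none of the
Euler numbers of $M$ is zero. Then $M$ is an irreducible normal variety with
rational singularities. In particular, it is Cohen--Macaulay.
\end{theorem}

The assumption is empty when ${\rm Lie}(G)$ has no ideal
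$\mathfrak{sl}(2,\RR)$, and it cannot be dropped (Remark \ref{sharp}). Known
counts of connected components now become counts of irreducible components.
For instance, by \cite{Hi2}, the space $\cM({\rm PSL}(n,\RR))$ with $n\geq3$ has
three irreducible components if $n$ is odd, and six if $n$ is even. The theorem
also has consequences for the topology of the character variety.

\begin{corollary}\label{maincor}
Let $M$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The set of Zariski dense representations in $M$ is path connected or
empty.
\item Every local minimum of the Hitchin function on $M$ is a global minimum
on $M$, and these minima form an irreducible variety.
\item If $M$ contains the trivial representation, then
$\pi_1(M)\cong\ZZ^{2gk}$, where $k$ is the dimension of the center of a maximal
compact subgroup of $G$.
\end{enumerate}
\end{corollary}

For compact groups and complex groups, (3) is due to Biswas, Lawton and Ramras
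\cite{BLR}, and we use their compact case.

Biswas and Wilkin \cite{BW} pass from a
principal Higgs bundle to a Higgs vector bundle, and use an invariant
orthogonal splitting to see that the gradient flow for the vector bundle
restricts to the principal bundle. We apply this idea
to the gradient flow of the Hitchin function. A similar restriction of the
Kuranishi map exhibits $\cM(G)$
locally as the quotient of a quadratic cone inside the cohomology of the adjoint
Higgs vector bundle. The splitting of that bundle produces enough explicit
directions in the cone to prove an inequality on weights along every Morse
stratum of the moment map. Teleman's quantization theorem \cite{Te} converts
the inequality into a vanishing theorem, and an induction finishes the proof.
Induction over slices is also used in \cite{HSS}, there in combination with jet
schemes. The use of weights on unstable strata to control local cohomology goes
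back to Van den Bergh \cite{VdB}, and our last step is a form of the criterion
of Flenner and Watanabe for graded rings \cite{Fl,Wa}.

We work throughout with an arbitrary cyclic grading of a semisimple Lie
algebra. Section \ref{s2} constructs the quadratic cone. Section \ref{s3} shows
that it is a complete intersection and proves the inequality on weights.
Theorem \ref{general} in Section \ref{s4} is the general form of Theorem
\ref{main}. Corollary \ref{maincor} is proved in Section \ref{s5}.

\section{The quadratic cone}\label{s2}

Fix an integer $m\geq1$ and a graded complex semisimple Lie algebra
\begin{equation}\label{grading}
\fg\,=\,\bigoplus_{j\in\ZZ/m}\fg_j\, ,
\end{equation}
with Killing form $B$. Let $H$ be a connected reductive group with Lie algebra
$\fg_0$, equipped with a representation $H\longrightarrow{\rm GL}(\fg)$ that
integrates the adjoint action of $\fg_0$. Its kernel is finite.

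A \emph{Higgs pair} $(E,\varphi)$ consists of a holomorphic principal
$H$--bundle $E$ on $X$ and a section $\varphi\in H^0(X,E(\fg_1)\otimes K_X)$.
Take $m=2$, with \eqref{grading} the complexified Cartan decomposition of
${\rm Lie}(G)$ and $H$ the complexification of a maximal compact subgroup. Then
Higgs pairs are the $G$--Higgs bundles. For $m=1$ they are the Higgs bundles of
a complex group, and for general $m$ they are called cyclic Higgs bundles. A
$\ZZ$--grading, reduced modulo a large $m$, gives systems of Hodge bundles.

A Higgs pair defines a Higgs vector bundle of degree zero
\begin{equation}\label{W}
W\,=\,E(\fg)\,=\,\bigoplus_j W_j\, ,\qquad \Phi\,=\,\ad\varphi\, .
\end{equation}
We use the following foundational results; see \cite{GGM1,GR,Sc}.

The pair $(E,\varphi)$ is semistable, respectively polystable, if and only if
$(W,\Phi)$ is. The semistable pairs form an algebraic stack $\mathfrak M$,
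locally of finite type and with affine diagonal. Their moduli space $\cM$ is the
good moduli space of $\mathfrak M$, and its points are the polystable pairs. A
polystable pair has a reductive automorphism group, and it admits a solution of
Hitchin's equation. The solution induces a harmonic metric on $W$ for which the
$W_j$ are mutually orthogonal. It also induces a conjugate linear involution $*$
of $W$, taking $W_j$ to $W_{-j}$, such that $\ad(\xi^*)$ is the adjoint of
$\ad\xi$. In the case of a real group, $\cM=\cM(G)$ is homeomorphic to the space
of conjugacy classes of reductive representations of $\pi_1(X)$ in $G$.

Fix a polystable pair $(E,\varphi)$. Let $A$ be its automorphism group, and let
$A^\circ$ be the identity component. On the smooth forms
$\mathcal A^\bullet(W)$ we have the operators
$$
D''\,=\,\overline\partial_W+\Phi\, ,\qquad D'\,=\,\partial_W+\Phi^*\, .
$$
Both are derivations of the Lie bracket, of square zero. By the K\"ahler
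identities for harmonic bundles \cite[Section 2]{Si1}, they have the same
Laplacian, and $D'$ anticommutes with $(D'')^*$. Let $\mathcal H$ be the
harmonic projection and $\mathcal G$ the Green operator. A section of a harmonic
bundle that is killed by $D''$ is killed by $D'$. Applied to $\End(W)$, this
shows that every endomorphism of $(W,\Phi)$ commutes with $D'$. By the K\"ahler
identities it then commutes with $(D'')^*$, $\mathcal H$ and $\mathcal G$.

There is an orthogonal decomposition
\begin{equation}\label{L}
\mathcal A^\bullet(W)\,=\,\bigoplus_jL_j\, ,\qquad
L_j\,=\,\bigoplus_{p,q}\mathcal A^{p,q}(W_{j+p})\, ,
\end{equation}
with $[L_i,L_j]\subset L_{i+j}$. It is preserved by $D''$, and hence by
$(D'')^*$, $\mathcal H$ and $\mathcal G$. Write $\HH^k_j$ for the $k$--th
cohomology of $(L_j,D'')$, which we identify with the space of harmonic forms.
The differential graded Lie algebra $L_0$ controls the deformations of
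$(E,\varphi)$; compare \cite{BR}.

The elements of $\bigoplus_j\HH^0_j$ are the parallel sections of $W$ that
commute with $\varphi$ and $\varphi^*$. Let $\fz$ be the Lie algebra generated by
$\HH^0_{-1}$, $\HH^0_0$ and $\HH^0_1$. It is graded and stable under $*$. We have
$\fz_j=\HH^0_j$ for $j=0,\pm1$, and $\fz_0={\rm Lie}(A)$. Evaluation at a point
of $E$ embeds $\fz$ in $\fg$. Stability under $*$ implies that $\fz$ is
reductive,
\begin{equation}\label{sc}
\fz\,=\,\fs\oplus\fc\, ,\qquad \fs\,=\,[\fz,\fz]\, ,
\end{equation}
that the center $\fc$ consists of semisimple elements of $\fg$, and that $B$ is
nondegenerate on $\fs$ and on $\fc$.

Put
$$
N_j\,=\,\HH^1_j\, ,\qquad N\,=\,\bigoplus_jN_j\, ,\qquad U\,=\,N_0\, .
$$
The bracket makes $N$ a graded $\fz$--module. It is semisimple, because $\xi^*$
acts as the adjoint of $\xi$. By Serre duality,
$\omega(u,v)=\int_XB(u\wedge v)$ is an invariant symplectic form on $N$, which
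pairs $N_j$ perfectly with $N_{-1-j}$. Serre duality also gives
$\HH^2_0=\fz_{-1}^*=\fz_1$. Define the $A$--equivariant quadratic map
$q:U\longrightarrow\fz_1$ by $q(u)=\frac12\mathcal H[u,u]$. Equivalently,
\begin{equation}\label{q}
B(x,q(u))\,=\,\tfrac12\,\omega([x,u],u)\qquad\text{for all } x\in\fz_{-1}\, .
\end{equation}
Let $Y=q^{-1}(0)\subset U$ be the scheme theoretic zero fiber.

For Higgs vector bundles the next lemma is the quadraticity theorem of Goldman,
Millson and Simpson \cite{GM,Si1,Si2}. The splitting \eqref{L} carries it over
to pairs.

\begin{lemma}\label{kur}
The completion of $Y$ at the origin is an $A$--equivariant formal miniversal
deformation space of $(E,\varphi)$.
\end{lemma}

\begin{proof}
For $u\in U$, define a formal series $\eta=\sum_{k\geq1}\eta_k$ by
$$
\eta_1\,=\,u\, ,\qquad
\eta_k\,=\,-\tfrac12\,(D'')^*\mathcal G\sum_{i+j=k}[\eta_i,\eta_j]\, .
$$
All the $\eta_k$ lie in $L_0$, and they depend $A$--equivariantly on $u$. By
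Kuranishi's construction \cite{GM}, the series $\eta$ is a miniversal
deformation over the formal scheme $\{\mathcal H[\eta,\eta]=0\}$.

The operator $(D'')^*\mathcal G$ anticommutes with $D'$, so by induction every
$\eta_k$ is $D'$--closed. For $k\geq2$ it is also orthogonal to the harmonic
forms, so it is $D'$--exact. Hence $[\eta,\eta]-[u,u]$ is $D'$--exact, and
$\mathcal H[\eta,\eta]=2q(u)$.
\end{proof}

For a point $y\in\cM$, let
\begin{equation}\label{nu}
\nu(y)\,=\,\dim\HH^0_0+\dim\HH^2_0\, ,
\end{equation}
computed for the polystable pair $y$. At our fixed pair this number is
$\dim\fz_0+\dim\fz_{-1}$.

\begin{proposition}\label{local}
There is a connected scheme $T$ with \'etale maps to $\cM$ and to $Y\git A$, and
a point of $T$ lying over both $(E,\varphi)$ and the origin. If a point of $T$
lies over $y\in\cM$ and over a closed orbit $A\cdot u\subset Y$, then
\begin{equation}\label{nuu}
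\nu(y)\,=\,\dim\{\xi\in\fz_0\mid[\xi,u]=0\}+
\dim\{x\in\fz_{-1}\mid[x,u]=0\}\, .
\end{equation}
\end{proposition}

\begin{proof}
We use Luna's slice theorem in the form given in \cite[Section 4]{AHR}. Suppose
that two stacks with affine diagonal and good moduli spaces have closed points
with the same stabilizer $A$, and with equivariantly isomorphic formal
miniversal deformation spaces. Then these points have a common \'etale
neighborhood $[S/A]$, with $S$ affine, and both maps from $[S/A]$ are pulled
back from \'etale maps of the good moduli spaces. By Lemma \ref{kur} this
applies to $\mathfrak M$ and $[Y/A]$. Let $T$ be the connected component of
$S\git A$ containing the base point.

These maps preserve closed points, stabilizers, and spaces of first order
deformations. So, at $y$,
$$
\dim\HH^0_0\,=\,\dim A_u\, ,\qquad
\dim\HH^1_0\,=\,\dim\ker dq_u-\dim A\cdot u\, .
$$
The Euler characteristic of $L_0$ is locally constant by Riemann--Roch, so at
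$y$ it equals $\dim A-\dim U+\dim\fz_1$. It follows that
$\dim\HH^2_0=\dim{\rm coker}\,dq_u$ at $y$. By \eqref{q} we have
$B(x,dq_u(v))=\omega([x,u],v)$. Thus the cokernel is dual to
$\{x\in\fz_{-1}\mid[x,u]=0\}$.
\end{proof}

The decomposition $N=N^{\fz}\oplus[\fz,N]$ is graded, $A$--invariant and
$\omega$--orthogonal. Write its part of degree zero as
\begin{equation}\label{split}
U\,=\,U^0\oplus U'\, .
\end{equation}
By \eqref{q}, the map $q$ factors through the projection to $U'$. So
$Y=U^0\times Y'$ with $Y'=Y\cap U'$. The group $A^\circ$ acts trivially on $U^0$.

\begin{lemma}\label{drop}
In Proposition \ref{local}, if $u\notin U^0$, then $\nu(y)<\nu(E,\varphi)$.
\end{lemma}

\begin{proof}
Otherwise \eqref{nuu} shows that $\fz_0$ and $\fz_{-1}$ kill $u$. For
$\xi\in\fz_1$ we have $\xi^*\in\fz_{-1}$ and $[\xi^*,\xi]\in\fz_0$. Therefore
$$
\Vert[\xi,u]\Vert^2\,=\,\langle[[\xi^*,\xi],u],u\rangle+
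\Vert[\xi^*,u]\Vert^2\,=\,0\, .
$$
So all the generators of $\fz$ kill $u$, which means that $u\in U^0$.
\end{proof}

\section{Equations and weights of the cone}\label{s3}

Let $\fl$ be any $\ZZ/m$--graded semisimple Lie algebra, and let $\mathbf L_0$ be
the connected group of automorphisms of $\fl$ with Lie algebra $\fl_0$. We need
the following results of Vinberg \cite{Vi}, which hold for $\fl_1$ as well as
$\fl_{-1}$. Every fiber of $\fl_{-1}\longrightarrow\fl_{-1}\git\mathbf L_0$
consists of finitely many orbits, and the fiber through $0$ is the set of
nilpotent elements. There is a subspace of $\fl_{-1}$ consisting of commuting
semisimple elements, called a Cartan subspace, which meets the closure of every
orbit.

\begin{lemma}\label{vin}\mbox{}
\begin{enumerate}
\item Let $\fa\subset\fl_{-1}$ be a subspace of commuting semisimple elements.
For general $x\in\fa$,
$$
\dim[\fl_0,x]\,=\,\tfrac1m\rank(\ad x)\,\geq\,\dim\fa\, .
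$$
If equality holds and $\fa\neq0$, then $\dim[\fl_0,x']=1$ for some $x'\in\fa$.
\item For each $d\geq0$, the set $\{x\in\fl_{-1}\mid\dim[\fl_0,x]=d\}$ has
dimension at most $2d$.
\item A subspace of $\fl_1$ consisting of nilpotent elements has dimension at
most $\dim\fl_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any semisimple $x\in\fl_{-1}$, the map $\ad x$ is an automorphism of degree
$-1$ of $[\fl,x]$. So the $m$ graded pieces of $[\fl,x]$ have the same
dimension, and one of them is $[\fl_0,x]$. The automorphism of $\fl$ defining
the grading multiplies the weights of $\fa$ on $\fl$ by a primitive $m$--th root
of unity. The nonzero weights thus fall into orbits of size $m$. Choose one
weight from each orbit. Then $\dim[\fl_0,x]$ is the sum of the multiplicities of
the chosen weights that do not vanish on $x$. The chosen weights span $\fa^*$,
since $\fl$ has no center, and this gives the inequality. In the case of
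equality they form a basis and have multiplicity one, and we take $x'$ in the
dual basis. This proves (1).

For (2), let $\fa$ be a Cartan subspace. The set in question meets each fiber of
the quotient map in finitely many orbits of dimension $d$. Its image in the
quotient is contained in the image of $\{a\in\fa\mid\dim[\fl_0,a]\leq d\}$. By
the formula just found, the latter set is a finite union of subspaces. Each of
them has dimension at most $d$ by (1).

Statement (3) holds because there are only finitely many nilpotent orbits.
\end{proof}

\begin{definition}\label{exc}
A polystable pair is \emph{exceptional} if $g=2$ and $\HH^0_{-1}$ contains a
semisimple element $x$ with $\dim[\fg_0,x]=1$.
\end{definition}

We now construct two subspaces of $U'$, one from each summand of \eqref{sc}.

Write $W=(\fs\otimes\cO_X)\oplus W'$, where $W'$ is the orthogonal complement
for $B$. This decomposition is graded, and it is preserved by $\Phi$ and by
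$\fz$. The Higgs field vanishes on the first summand. We get an
$\omega$--orthogonal decomposition of graded $\fz$--modules
$N=(\fs\otimes H^1(X,\CC))\oplus N'$. The degree zero part of the first summand
is
\begin{equation}\label{Us}
U_{\fs}\,=\,(\fs_0\otimes H^{0,1}(X))\oplus(\fs_1\otimes H^{1,0}(X))
\,\cong\,\fs_0^{\oplus g}\oplus\fs_1^{\oplus g}\, .
\end{equation}
It lies in $U'$ because $\fs=[\fs,\fs]$. With dual bases of $H^{0,1}(X)$ and
$H^{1,0}(X)$, formula \eqref{q} gives
\begin{equation}\label{qs}
q((a,b)+v)\,=\,\sum_{i=1}^g[a_i,b_i]+q(v)
\end{equation}
for $(a,b)\in U_{\fs}$ and $v\in U\cap N'$.

Next fix a general element $x\in\fc_{-1}$, and put
\begin{equation}\label{Uc}
U_{\fc}\,=\,U\cap[x,N]\,\subset\,U'\cap N'\, .
\end{equation}
Since $A^\circ$ fixes $x$, this is an $A^\circ$--submodule.

\begin{lemma}\label{center}
The quadratic form $B(x,q(\cdot))$ on $U_{\fc}$ is nondegenerate and
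$A^\circ$--invariant. Moreover $\dim U_{\fc}\geq2\dim\fc_1$. The inequality is
strict if $\fc_1\neq0$ and $(E,\varphi)$ is not exceptional.
\end{lemma}

\begin{proof}
The element $x$ acts semisimply on $N$ and preserves $\omega$. Hence $\omega$ is
nondegenerate on $[x,N]$, and $x$ acts there as an automorphism of degree $-1$.
In particular it maps $U_{\fc}$ isomorphically onto $[x,N]\cap N_{-1}$, which is
dual to $U_{\fc}$. The first assertion now follows from \eqref{q}.

The space $[x,N]$ is the first cohomology of the direct summand $[x,W]$ of
$(W,\Phi)$. By Riemann--Roch its dimension is at least $(2g-2)\rank(\ad x)$. Its
$m$ graded pieces have equal dimension. So Lemma \ref{vin}(1), applied to
$\fc_{-1}\subset\fg_{-1}$, gives
$$
\dim U_{\fc}\,\geq\,(2g-2)\dim[\fg_0,x]\,\geq\,2\dim\fc_{-1}\,=\,2\dim\fc_1\, .
$$
If $\fc_1\neq0$ and equality holds throughout, then $g=2$, and the same lemma
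shows that the pair is exceptional.
\end{proof}

\begin{proposition}\label{ci}
The components of $q:U'\longrightarrow\fz_1$ form a regular sequence.
\end{proposition}

\begin{proof}
We must show that $Y'$ has codimension at least $\dim\fz_1$ in $U'$. Every
irreducible component of the cone $Y'$ contains the origin. So it is enough to
find a linear subspace of $U'$ in which the zero set of $q$ has at least that
codimension.

First consider $Y\cap U_{\fs}$. The cokernel of $b\longmapsto\sum[a_i,b_i]$ is
dual to the fiber over $a$ of
$$
I\,=\,\{(a,\xi)\in\fs_0^{\oplus g}\times\fs_{-1}\mid[a_i,\xi]=0
\text{ for all }i\}\, .
$$
Hence $\dim(Y\cap U_{\fs})=(g-1)\dim\fs_1+\dim I$. Projecting $I$ to $\fs_{-1}$
and using Lemma \ref{vin}(2), we get
$$
\dim I\,\leq\,\max_{d\geq0}\big(2d+g(\dim\fs_0-d)\big)\,=\,g\dim\fs_0\, .
$$
So $Y\cap U_{\fs}$ has codimension at least $\dim\fs_1$ in $U_{\fs}$.

Now let $q_{\fc}$ be the component of $q$ in $\fc_1=\fc_{-1}^*$. Let
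$\ell\subset\fc_{-1}^*$ be a line spanned by a weight of $\fc_{-1}$ on $\fg$. Let
$N_\ell\subset[x,N]$ be the sum of the weight spaces in $N$ of the nonzero
weights in $\ell$. It is graded, and it is nonzero by Riemann--Roch. The spaces
$N_\ell$ are mutually $\omega$--orthogonal. As in Lemma \ref{center}, the space
$U_\ell=U\cap N_\ell$ is nonzero, and $B(x,q(\cdot))$ is nondegenerate on it. The
annihilator of $\ell$ in $\fc_{-1}$ kills $N_\ell$, so
$q_{\fc}(U_\ell)\subset\ell$.

The weights span $\fc_{-1}^*$. Choose such lines with
$\fc_1=\ell_1\oplus\cdots\oplus\ell_p$, and choose $u_i\in U_{\ell_i}$ with
$q_{\fc}(u_i)\neq0$. On the span $U_1$ of the $u_i$ we have
$$
q_{\fc}\Big(\sum t_iu_i\Big)\,=\,\sum t_i^2\,q_{\fc}(u_i)\, ,
$$
which vanishes only at the origin. By \eqref{qs}, the zero set of $q$ in
$U_{\fs}\oplus U_1$ is therefore $Y\cap U_{\fs}$. Its codimension there is at
least $\dim\fs_1+p=\dim\fz_1$.
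\end{proof}

Let $\lambda:\CC^*\longrightarrow A^\circ$ be a one--parameter subgroup, possibly
trivial. For an $A^\circ$--module $V$ and a real number $c$, define
\begin{equation}\label{sigma}
\sigma_c(V)\,=\,\sum_w\max(c-w,0)\, ,
\end{equation}
where $w$ runs over the weights of $\lambda$ on $V$, with multiplicity. If $V$ is
self--dual, its weights add up to zero, and so
\begin{equation}\label{selfdual}
\sigma_c(V)\,\geq\,c\dim V\, .
\end{equation}

\begin{proposition}\label{weights}
Assume that $\fz_1\neq0$ and that $(E,\varphi)$ is not exceptional. Then for
every $\lambda$ and every $c>0$,
$$
\sigma_{2c}(\fz_1)+\sigma_0(\fz_0)\,<\,\sigma_c(U')\, .
$$
\end{proposition}

\begin{proof}
The weights on $\fc$ are zero. By Lemma \ref{center} and \eqref{selfdual},
\begin{equation}\label{w1}
\sigma_{2c}(\fc_1)\,=\,2c\dim\fc_1\,\leq\,\sigma_c(U_{\fc})\, ,
\end{equation}
and this is strict if $\fc_1\neq0$.

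For $w\leq0$ we have $2c-w\leq2(c-w)$. For $w>0$ we have
$\max(2c-w,0)\leq\max(c-w,0)+c$. The sum of the positive weight spaces in $\fs_1$
consists of nilpotent elements, so its dimension is at most $\dim\fs_0$ by Lemma
\ref{vin}(3). Since $\fs_0$ is self--dual, we obtain
\begin{equation}\label{w2}
\sigma_{2c}(\fs_1)\,\leq\,2\sigma_c(\fs_1)+c\dim\fs_0
\,\leq\,2\sigma_c(\fs_1)+\sigma_c(\fs_0)\, .
\end{equation}
Finally,
\begin{equation}\label{w3}
\sigma_0(\fz_0)\,=\,\sigma_0(\fs_0)\,\leq\,\sigma_c(\fs_0)\, .
\end{equation}
This is strict if $\fs_0\neq0$, because then some weight on $\fs_0$ is
nonpositive. By Lemma \ref{vin}(2) with $d=0$, we have $\fs_0\neq0$ whenever
$\fs_1\neq0$.

As $\fz_1\neq0$, one of \eqref{w1} and \eqref{w3} is strict. Add the three
inequalities. By \eqref{Us} and $g\geq2$, the sum of the right hand sides is at
most $\sigma_c(U_{\fs}\oplus U_{\fc})\leq\sigma_c(U')$.
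\end{proof}

\section{Rationality of the singularities}\label{s4}

A scheme $Z$ of finite type over $\CC$ has \emph{rational singularities} if it is
normal and $R^i\pi_*\cO=0$ for $i>0$, where $\pi$ is a resolution of $Z$. This
condition is open, and it is local in the \'etale topology. Boutot's theorem
\cite{Bo} says that it passes from an affine scheme to its quotient by a
reductive group.

Let $\cN\subset U'$ be the null cone of $A^\circ$. Let
$\widehat A=A^\circ\times\CC^*$ act on $U'$, the second factor by scalars. The
null cone is a finite disjoint union of smooth invariant strata \cite{Ki}. They
are the origin and the cones over the unstable Morse strata of the norm square
of the moment map on $\mathbb P(U')$. Each stratum $S$ comes with a
one--parameter subgroup $\lambda$ of $A^\circ$ and an integer $c>0$. For the
origin, $\lambda$ is trivial and $c=1$. We have $S=A^\circ\times_PS_0$, where $P$
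is the parabolic subgroup whose Lie algebra is the part of $\fz_0$ of
nonnegative weight, and $S_0$ is open in the part of $U'$ of weight at least
$c$. Put
\begin{equation}\label{eta}
\widehat\lambda(t)\,=\,(\lambda(t),t^{-c})\, ,\qquad
\eta_S\,=\,\sigma_c(U')-\sigma_0(\fz_0)\, .
\end{equation}
At a point of $S_0$ fixed by $\widehat\lambda$, the normal space to $S$ is the
part of $U'$ of weight less than $c$, divided by a copy of the part of $\fz_0$
of negative weight. So $\widehat\lambda$ acts on its determinant with weight
$-\eta_S$.

We use the following form of the quantization theorem; see \cite[Section 2]{Te}
and \cite[Theorem 3.29]{HL}. \emph{Let $V$ be a finite dimensional
$\widehat A$--module. Suppose that for every stratum $S$, all the weights of
$\widehat\lambda$ on $V$ are less than $\eta_S$. Then the restriction map
\begin{equation}\label{tel}
H^i(U',\cO\otimes V)^{\widehat A}\,\longrightarrow\,
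H^i(U'\setminus\cN,\cO\otimes V)^{\widehat A}
\end{equation}
is an isomorphism for all $i$.} We recall the reason, in order to fix the
signs. The local cohomology along $S$ is built from $V$, the determinant of the
normal bundle, its symmetric powers, the functions on $S_0$, and the cochains of
the nilradical of ${\rm Lie}(P)$. The last three have nonpositive weights for
$\widehat\lambda$. So all the total weights are negative, and there are no
invariants.

In the next proposition, a subscript $k$ denotes the part that is homogeneous of
degree $k$ on $U'$.

\begin{proposition}\label{vanish}
Assume that $\fz_1\neq0$ and that $(E,\varphi)$ is not exceptional. For all
$k\geq0$,
$$
H^i(Y'\setminus\cN,\cO)^{A^\circ}_k\,=\,
\begin{cases}\CC[Y']^{A^\circ}_k&\text{if }i=0,\\ 0&\text{if }i>0.\end{cases}
$$
\end{proposition}

\begin{proof}
Let $\CC^*$ act on $\fz_1$ with weight two, so that $q$ is
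$\widehat A$--equivariant. Let $\CC_k$ be the character of $\CC^*$ of weight $k$.
By Proposition \ref{ci}, the Koszul complex is a finite equivariant resolution
of $\cO_{Y'}\otimes\CC_k$ by the sheaves $\cO_{U'}\otimes V_j$, where
$V_j=\bigwedge^j\fz_1^*\otimes\CC_k$.

The weights of $\widehat\lambda$ on $\fz_1^*$ are the numbers $2c-w$, where $w$ is
a weight of $\lambda$ on $\fz_1$. Its weight on $\CC_k$ is $-ck\leq0$. So its
weights on $V_j$ are at most $\sigma_{2c}(\fz_1)$, which is less than $\eta_S$ by
Proposition \ref{weights}. Thus \eqref{tel} is an isomorphism for every $V_j$,
and hence the same is true for $\cO_{Y'}\otimes\CC_k$. The proposition follows
because $Y'$ is affine.
\end{proof}

\begin{theorem}\label{general}
Let $M$ be a connected component of $\cM$ that contains no exceptional pair.
Then $M$ is an irreducible normal variety with rational singularities.
\end{theorem}

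\begin{proof}
A connected normal scheme is irreducible, so it suffices to prove that $M$ has
rational singularities. Suppose that it does not. Among the points where this
fails, choose $(E,\varphi)$ with $\nu$ minimal. Put
$$
R\,=\,\CC[Y]^A\,=\,(\CC[U^0]\otimes\CC[Y'])^A\, .
$$
By Proposition \ref{local}, we reach a contradiction if we show that $\Spec R$
has rational singularities. If $\fz_1=0$, then $Y=U$, and this is Boutot's
theorem. So assume that $\fz_1\neq0$.

Grade $R$ by the degree on $U'$, and let $R_+$ be the ideal of elements of
positive degree. A point of $\Spec R$ outside the zero set $V(R_+)$ is
represented by a closed orbit that is not in $U^0$. By Lemma \ref{drop} and the
minimality of $\nu$, the singularities are rational at all such points near the
origin. Scalar multiplication on $U$ preserves $V(R_+)$ and contracts $\Spec R$
to the origin. Therefore $R_f$ has rational singularities for every homogeneous
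$f\in R_+$.

Consider the weighted blow--up
$$
\pi\,:\,Z\,=\,\Proj\bigoplus_{n\geq0}R_{\geq n}\,\longrightarrow\,\Spec R\, .
$$
It is projective, and it is an isomorphism over the complement of $V(R_+)$. The
scheme $Z$ is covered by the open sets $\Spec\,(R_f)_{\geq0}$, for homogeneous
$f\in R_+$. The ring $(R_f)_{\geq0}$ is the degree zero part of $R_f[s]$, where
$s$ has degree $-1$. So $Z$ has rational singularities by Boutot's theorem.

The affine open sets $\{f\neq0\}\subset Y$ cover exactly
$U^0\times(Y'\setminus\cN)$. Comparing the two \v{C}ech complexes, we get
$$
H^i(Z,\cO)\,=\,\bigoplus_{k\geq0}
\Big(\CC[U^0]\otimes H^i(Y'\setminus\cN,\cO)^{A^\circ}_k\Big)^{A/A^\circ}\, .
$$
By Proposition \ref{vanish}, this is $R$ for $i=0$, and it is zero for $i>0$.

Since $\Spec R$ is nonempty and connected, so is $Z$. Being normal, $Z$ is
irreducible, and $R=H^0(Z,\cO)$ is a normal domain. The open set $\Spec R_f$ is
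dense in $\Spec\,(R_f)_{\geq0}$, so $\pi$ is birational. Compose $\pi$ with a
resolution of $Z$. By the Leray spectral sequence, the resulting resolution of
$\Spec R$ has no higher direct images of $\cO$. Thus $\Spec R$ has rational
singularities, which is the desired contradiction.
\end{proof}

There are no exceptional pairs when $g\geq3$. There are none when $m=1$, because
adjoint orbits have even dimension. There are none among systems of Hodge
bundles, because then $\fg_{-1}$ consists of nilpotent elements.

\begin{proof}[Proof of Theorem \ref{main}]
Here $m=2$. Suppose that $M$ contains an exceptional pair, with $x$ as in
Definition \ref{exc}. Then $g=2$ and $\rank(\ad x)=2$. So, for a Cartan subalgebra
containing $x$, only one pair of opposite roots is nonzero on $x$. In an
irreducible root system of rank at least two, the roots other than a given
opposite pair span. Hence $x$ lies in an ideal $\mathfrak{sl}(2,\CC)$ of $\fg$.
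The Cartan involution sends $x$ to $-x$, so this ideal is the complexification
of an ideal $\mathfrak{sl}(2,\RR)$ of ${\rm Lie}(G)$.

The corresponding summand of $W_1$ is $L\oplus L^{-1}$, where $L$ is a line bundle
whose degree is the Euler number up to sign. The section $x$ is nonzero and
semisimple at every point, so its component in $L$ vanishes nowhere. The Euler
number is therefore zero, contrary to the assumption. So Theorem \ref{general}
applies.
\end{proof}

\begin{remark}\label{sharp}
Let $G={\rm SL}(2,\RR)$, and take the representation ${\rm diag}(\chi,\chi^{-1})$,
where $\chi$ is a nontrivial character with values in $\RR_{>0}$. Then
$A=\{\pm1\}$ acts trivially on $U$, and $\fz=\fc_1$ has dimension one. The space
$U'=U_{\fc}$ has dimension $2g-2$, and $q$ is a nondegenerate quadratic form on
it. For $g=2$ the local model is $\CC^2\times\{uv=0\}$, which is not normal. This
agrees with the phenomenon found in \cite{MW}.
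\end{remark}

\section{Minima of the Hitchin function}\label{s5}

The group $\CC^*$ acts algebraically on $\cM(G)$ by
$t\cdot(E,\varphi)=(E,t\varphi)$. The Hitchin function
$$
\mathcal E(E,\varphi)\,=\,\Vert\varphi\Vert^2_{L^2}\,=\,\Vert\Phi\Vert^2_{L^2}
$$
is computed with the harmonic metric. It is continuous and proper on each
component \cite{Hi1,Hi2}.

\begin{lemma}\label{flow}
If $y\in\cM(G)$ is not fixed by $\CC^*$, then $t\longmapsto\mathcal E(t\cdot y)$ is
strictly increasing on $\RR_{>0}$. The function $\mathcal E$ is locally constant
on the fixed locus.
\end{lemma}

\begin{proof}
The value $\mathcal E(y)$ is the sum of the Hitchin functions of the stable
summands of $(W,\Phi)$. On the moduli space of stable Higgs vector bundles, the
action of $\RR_{>0}$ is the upward gradient flow of the Hitchin function, up to
parametrization \cite{Hi1}. So $\mathcal E(t\cdot y)$ is strictly increasing
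unless all the summands are fixed.

Suppose that they are all fixed. By \cite[Lemma 4.1]{Si1}, there is a semisimple
holomorphic endomorphism $\xi$ of $W$, with integer eigenvalues, such that
$[\xi,\Phi]=\Phi$. As in \cite{BW}, use the invariant splitting
$\End(\fg)=\ad(\fg)\oplus\ad(\fg)^\perp$ to project $\xi$ to $W$, and then project
to $W_0$. The result is a holomorphic section $\zeta$ of $E(\fg_0)$ with
$[\zeta,\varphi]=\varphi$. Exponentiating $\zeta$ shows that $y$ is fixed.

Conversely, if $y$ is fixed, then so are the summands, because $\CC^*$ is
connected. Pairing Hitchin's equation with $\xi$ and integrating expresses
$\mathcal E(y)$ as a fixed constant times an integer combination of the degrees
of the eigenbundles of $\xi$. So $\mathcal E$ takes a discrete set of values on
the fixed locus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
We begin with (2). Let $y$ be a local minimum. It is a fixed point by Lemma
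\ref{flow}. Since $M$ is normal, Sumihiro's theorem \cite{Su} gives an invariant
affine neighborhood $\Omega_y=\Spec R$ of $y$. Write $R=\bigoplus_kR_k$, where
$r(t\cdot y')=t^kr(y')$ for $r\in R_k$. The ring $R$ is a domain.

Suppose that $R_k\neq0$ for some $k<0$. Then
$\Proj\bigoplus_{k\leq0}R_k\longrightarrow\Spec R_0$ is projective and dominant,
hence surjective. So there is a point $y'\in\Omega_y$, with the same image as $y$
in $\Spec R_0$, at which some function of negative weight is nonzero. The closure
of the orbit of $y'$ contains the fixed point $y$, and necessarily
$t\cdot y'\to y$ as $t\to\infty$. By Lemma \ref{flow}, the point $y$ is then not a
local minimum. This contradiction shows that $R_k=0$ for all $k<0$.

Consequently the fixed locus $F_y$ of $\Omega_y$ is the irreducible variety
$\Spec R_0$, and every point of $\Omega_y$ has a limit in $F_y$ as $t\to0$. Let
$y_1$ and $y_2$ be two local minima. As $M$ is irreducible, $\Omega_{y_1}$ meets
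$\Omega_{y_2}$. Taking a limit, we see that $F_{y_1}$ meets $F_{y_2}$, and so
$\mathcal E(y_1)=\mathcal E(y_2)$. A global minimum exists by properness.
Therefore every local minimum is global. The set $F$ of minima is covered by the
irreducible open subsets $F_y$, any two of which meet. So $F$ is irreducible.

For (3), let $\Omega$ be the union of the $\Omega_y$. The action of $t\in[0,1]$ is a
deformation retraction of $\Omega$ onto $F$. The fundamental group of a nonempty
Zariski open subset of a normal variety surjects onto that of the variety. Hence
$\pi_1(F)\longrightarrow\pi_1(M)$ is surjective.

Now let $M$ contain the trivial representation. Then $F$ is the locus
$\varphi=0$, which is the identity component of the character variety of a
maximal compact subgroup. By \cite{BLR}, we have $\pi_1(F)\cong\ZZ^{2gk}$.
Extension of the structure group to $H/[H,H]\cong(\CC^*)^k$ gives a map
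$M\longrightarrow{\rm Jac}(X)^k$. Bundles for the connected center of $H$ give a
map ${\rm Jac}(X)^k\longrightarrow F$, and the composite of the two is an isogeny.
So the homomorphism
$$
\ZZ^{2gk}\,\cong\,\pi_1(F)\,\longrightarrow\,\pi_1(M)\,\longrightarrow\,
\pi_1({\rm Jac}(X)^k)\,\cong\,\ZZ^{2gk}
$$
has finite cokernel, and is therefore injective. This proves (3).

For (1), let $\mathbf G$ be the adjoint group of $\fg$. If
$\mathbf G'\subset\mathbf G$ is a proper reductive subgroup, then
$\mathbf G/\mathbf G'$ is affine of positive dimension. So $\mathbf G'$ fixes a
nonzero vector in some nontrivial irreducible $\mathbf G$--module $V$. Thus a
reductive representation is Zariski dense if and only if it has no nonzero
invariant vector in any such $V$.

The invariant vectors correspond to the holomorphic sections of $E(V)$ killed by
$\varphi$ \cite[Lemma 1.2]{Si1}. By semicontinuity, the existence of a nonzero
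such section defines a closed substack of $\mathfrak M$, and hence a Zariski
closed subset of $M$. So the Zariski dense representations form the complement
of countably many Zariski closed subsets of $M$. Since $M$ is irreducible, any
two points of this complement lie on an irreducible curve. Each of the closed
subsets meets that curve in a finite set. The normalization of the curve remains
path connected after the removal of countably many points, and (1) follows.
\end{proof}

\end{document}
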